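# p-adic L-functions for GL(n)

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the bounded p-adic L-function predicted by Coates, Perrin-Riou and Panchishkin for cuspidal automorphic representations of $\mathrm{GL}_n/\mathbb Q$ of regular weight, for every $n$ and with no self-duality assumption. A single measure interpolates the critical values, with the predicted factors at $p$ and at $\infty$. We deduce non-vanishing of twisted central values and obtain p-adic L-functions for all symmetric powers of ordinary non-CM modular forms of weight at least 3. The local input is the open-orbit formula of Li, Liu, Su and Sun.

## 1. Results

Fix a prime $p$ and an isomorphism $\mathbb C\simeq\overline{\mathbb Q}_p$, with $\operatorname{val}(p)=1$. Let $\psi$ be the character of $\mathbb A/\mathbb Q$ with $\psi_\infty(y)=e^{2\pi \mathrm i y}$, and let $\gamma(s,\omega)$ be Tate's gamma factor for $\psi$. As in [LLSS], $I(\nu)$ denotes normalized induction from the lower triangular Borel subgroup $\bar B$.

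Let $\Pi$ be a regular algebraic cuspidal representation of $\mathrm{GL}_n(\mathbb A)$, $n\ge2$, of weight $\mu_1\ge\dots\ge\mu_n$. Its infinitesimal character is $a_i=\mu_i+\frac{n+1}2-i$. By [Cl], $\mu_i+\mu_{n+1-i}=\mathsf w$ is independent of $i$, and $\Pi=\Pi^u\otimes|\det|^{\mathsf w/2}$ with $\Pi^u$ unitary.

Put $m=\lfloor n/2\rfloor$, choose $h\in\{m,n-m\}$, and put $s_h=h-\frac{n-1}2$. We use two hypotheses.

- **(R)** $\mu_1>\mu_2>\dots>\mu_m$.
- **(P$_h$)** $\Pi_p$ is a quotient of $I(\nu_{1,p},\dots,\nu_{n,p})$, where $\operatorname{val}\big((\nu_{1,p}\cdots\nu_{h,p})(p)\big)=-(a_1+\dots+a_h)$.

For unramified $\Pi_p$, (P$_h$) is Panchishkin's condition that the Newton and Hodge polygons meet at $h$. It holds whenever $\Pi$ is ordinary at $p$.

Let $\mathrm{Crit}_h$ be the set of Hecke characters $\xi=\chi|\cdot|^j$ such that:

- $\chi$ has finite order and $p$-power conductor;
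- $j$ is an integer with $-\mu_h\le j\le-\mu_{h+1}$;
- $s_h$ is critical for $L(s,\Pi\otimes\xi)$.

Define $\hat\xi(y)=\xi_p(y)y^j$ for $y\in\mathbb Z_p^\times$. The last condition is automatic for even $n$, and it prescribes the sign $\hat\xi(-1)$ for odd $n$. These sets account for all critical values of all twists of $p$-power conductor.

With $k_i=s_h+a_i+j$, put

$$
\mathcal L_h(\Pi,\xi)=\prod_{i=1}^h\frac{\Gamma(k_i)}{(2\pi \mathrm i)^{k_i}\,\gamma(s_h,\nu_{i,p}\xi_p)}\cdot L^{(p)}(s_h,\Pi\otimes\xi).\tag{1.1}
$$

Here $L^{(p)}$ omits the factors at $p$ and $\infty$. The gamma factors and the L-function are multiplied as functions of $s$ before evaluating; the proof shows that the result is finite. Up to a constant, the product over $i$ is the Coates–Perrin-Riou modified Euler factor at $p$ and $\infty$.

**Theorem 1.** *Assume* (R) *and* (P$_h$). *There are $\Omega^\pm\in\mathbb C^\times$ and a bounded measure $L_p$ on $\mathbb Z_p^\times$, with values in a finite extension of $\mathbb Q_p$, such that for every $\xi\in\mathrm{Crit}_h$*

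$$
\int_{\mathbb Z_p^\times}\hat\xi\,dL_p=\frac{\mathcal L_h(\Pi,\xi)}{\Omega^{\hat\xi(-1)}}\in\overline{\mathbb Q}.
$$

**Corollary 2.** *Suppose that $n$ and $\mathsf w$ are even, that $\mu_1>\dots>\mu_n$, and that* (P$_m$) *holds. Then $L(\frac12,\Pi^u\otimes\chi)\ne0$ for all but finitely many Dirichlet characters $\chi$ of $p$-power conductor.*

**Corollary 3.** *Let $f$ be a non-CM newform of weight at least 3 and level prime to $p$, ordinary at $p$. Then every $\mathrm{Sym}^r f$, $r\ge1$, has a bounded p-adic L-function as in Theorem 1.*

### Previous results

The existence of such a measure was conjectured in [CPR, Co, Pa]; see [LW, Conjectures A and B] for automorphic formulations. It is classical for $n\le2$. Loeffler and Williams [LW] proved it for $n=3$, and Dimitrakopoulou and Rockwood [DR] extended that case to small slope.

For $n\ge4$, the known constructions require $\Pi$ to come from a smaller group; see the introductions of [LW, DR]. Examples are representations with Shalika models [AG, DJR, LS] and Rankin–Selberg products [Ja, LS]. Corollary 2 was known in those settings [DJR, Ja]. Theorem 1 treats representations of general type in every rank.

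We do not remove (R) or treat $\Pi_p$ outside the principal series. We also do not identify $\Omega^\pm$ with motivic periods or prove Galois equivariance.

### Method

Following Mahnkopf [Ma], we pair $\Pi$ with Eisenstein classes $e_\xi$ on $\mathrm{GL}_{n-1}$. The obstacle in this approach is to bound their denominators. For $n=3$, [LW] do this with Beilinson's classes, and they note that no analogue is known in higher rank.

We avoid bounding the denominators. The classes $e_\xi$ are functionals on an Iwasawa module of rank one. We construct two kinds of elements in this module: Rankin–Selberg cycles, which see $L(s,\Pi\otimes\xi)$, and one boundary cycle, which sees a constant term. Their ratio gives a meromorphic p-adic L-function. Twisting the Rankin–Selberg cycle translates this function but does not change the module. This forces the function to have no poles.

The archimedean translation argument comes from [LLS]. The Rankin–Selberg cycles are modelled on [Ja, Lo, LS].

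## 2. Local tools

Put $H=\mathrm{GL}_{n-1}$, embedded diagonally in $\mathbf G=\mathrm{GL}_n\times H$. Write $N$ for an upper unipotent subgroup, and use bold letters for subgroups of $\mathbf G$.

Over a local field, let $Z(s,F)$ be the Rankin–Selberg integral of $F\in I(\nu)\otimes I(\nu')$. It is formed with the Jacquet integrals for $\psi$ and $\bar\psi$ respectively.

**The open-orbit formula** [LLSS, §1]. There is $z\in\mathbf G(\mathbb Z)$ such that $\bar{\mathbf B}z$ has open $H$-orbit and trivial stabilizer. Let $\operatorname{ex}$ denote the real exponent of a character. Suppose that $\operatorname{Re}s+\operatorname{ex}\nu_i+\operatorname{ex}\nu'_k$ is less than 1 for $i+k\le n$ and positive for $i+k>n$. Then

$$
\int_H F(zg)|\det g|^{s-\frac12}dg=G(s;\nu,\nu')\,Z(s,F),\tag{2.1}
$$

with absolute convergence on the left, where

$$
G(s;\nu,\nu')=\prod_{k<i,\ i+k\le n}(\nu_i\nu'_k)(-1)\prod_{i+k\le n}\gamma(s,\nu_i\nu'_k).
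$$

We will continue identities analytically from this range. Twist the characters by complex powers of $|\cdot|$ and let $F$ be a holomorphic section. Then $Z(s,F)/\prod_{i,k}L(s,\nu_i\nu'_k)$ is entire in $s$, and it is jointly holomorphic for large $\operatorname{Re}s$ [JPSS, J]. By Hartogs' lemma it is jointly holomorphic everywhere.

If $\omega$ is a character of $\mathbb R^\times$ equal to $y^a$ for $y>0$, Tate's functional equation gives

$$
\frac{\gamma(s,\omega)}{\gamma(s,\omega y^k)}=(2\pi\mathrm i)^{-k}\frac{\Gamma(s+a+k)}{\Gamma(s+a)}\qquad(k\in\mathbb Z).\tag{2.2}
$$

For a character $\omega=(\omega_p,\omega_\infty)$ of $\mathbb Q_p^\times\times\mathbb R^\times$ with archimedean exponent $a$, put

$$
\mathcal E(s,\omega)=\Gamma(s+a)(2\pi\mathrm i)^{-s-a}\gamma(s,\omega_p)^{-1}.
$$

Finally, realize the algebraic representation $F_\lambda$ of highest weight $\lambda$ as the space of regular functions satisfying $f(\bar bg)=\lambda(\bar b)f(g)$. Its highest weight vector $v_\lambda$ equals 1 on $N$. Over $\mathbb R$, multiplication of functions is an equivariant map $I(\nu)\otimes F_\lambda\to I(\nu\lambda)$.

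## 3. Eisenstein classes

In §§3–6 we take $h=m$ and write $\mathcal L(\xi)=\mathcal L_m(\Pi,\xi)$. Fix a sign that occurs in $\mathrm{Crit}_m$. Let $\Xi$ be the set of $\xi\in\mathrm{Crit}_m$ of that sign with

$$
s_m+j+\mathsf w/2\le1.\tag{3.1}
$$

This inequality is automatic for odd $n$. The symbol $\doteq$ means equality up to a nonzero factor independent of $\xi\in\Xi$.

### 3.1 Auxiliary data

Put $l=n-m$. Define a weight $\lambda$ of $H$ by

$$
\lambda_k=\mu_k-\mathsf w,\quad\lambda_{n-k}=1-\mu_k\quad(1\le k<m),\qquad\lambda_l=j,
$$

together with $\lambda_m=-\mathsf w/2$ if $n$ is odd. By (R),

$$
-\mu_{n-k}\le\lambda_k\le-\mu_{n+1-k}\qquad(1\le k\le n-1).\tag{3.2}
$$

Thus $\lambda$ is dominant, and the numbers $b_k=\lambda_k+\frac n2-k$ are strictly decreasing. Only $\lambda_l$ and $b_l$ depend on $\xi$.

Choose cuspidal representations $\tau_1,\dots,\tau_l$ as follows.

- For $k<m$, let $\tau_k$ be the twist by $|\det|^{(1-\mathsf w)/2}$ of the unitary representation attached to a $p$-ordinary newform of level prime to $p$ and weight $b_k-b_{n-k}+1\ge3$. One may take a form with CM by a field in which $p$ splits.
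- Let $\tau_l=\xi|\cdot|^{s_m-1/2}$. Its exponent is $b_l$.
- For odd $n$, let $\tau_m$ be $|\cdot|^{(1-\mathsf w)/2}$ times a nontrivial Dirichlet character of conductor prime to $p$. Choose its parity so that $(\tau_m/\tau_l)_\infty=y^{b_m-b_l}\operatorname{sgn}(y)$.

Let $S$ be a finite set of at least two primes, excluding $p$, that contains all other ramified primes. By twisting the $\tau_k$ with $k<m$ and enlarging $S$, arrange that the central characters of $\tau_1,\dots,\tau_l$ are pairwise distinct on $\mathbb Z_S^\times=\prod_{\ell\in S}\mathbb Z_\ell^\times$.

Let $M\subset H$ be the Levi subgroup with blocks $\{k,n-k\}$ for $k<m$, then $\{m\}$ if $n$ is odd, and finally $\{l\}$. Let $P=MU$ be the parabolic that is block upper triangular for this order of the blocks. Put

$$
\tau=\textstyle\bigotimes_k\tau_k,\qquad\Sigma=\operatorname{Ind}_P^H\tau,\qquad N_1=N\cap U.
$$

The roots $(i,k)$ of $N_1$ are those with $i<k<n-i$, together with $(m,l)$ when $n$ is odd. Hence

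$$
\dim N_1+m-1=\beta:=\lfloor(n-1)^2/4\rfloor .\tag{3.3}
$$

The roots of $N_1$ involving the index $l$ are exactly the $(k,l)$ with $k<l$. We also use the notation

$$
M_2=\mathrm{GL}_2^{m-1}\subset M,\qquad M'=\mathrm{SL}_2^{m-1},\qquad P'=M'U,\qquad\tau'=\textstyle\bigotimes_{k<m}\tau_k .
$$

For $v\in\{p,\infty\}$ and $k<m$, write $\tau_{k,v}$ as the generic quotient of $I(\nu'_{k,v},\nu'_{n-k,v})$. On blocks of size one put $\nu'_{k,v}=\tau_{k,v}$. We make these choices so that, for every index $k$,

$$
\operatorname{ex}\nu'_{k,\infty}=b_k,\qquad\operatorname{val}\nu'_{k,p}(p)=-b_k.\tag{3.4}
$$

### 3.2 Local vectors

For $v\in\{p,\infty\}$, consider the intertwining operator

$$
\mathcal I f(g)=\int_{N_1(\mathbb Q_v)}f(ug)\,du
$$

from $I(\nu'_v)$ to the representation induced from $(\bar B\cap M)U$. By the formula for local coefficients [Sh], the operator $C(\nu'_v)\mathcal I$ preserves Whittaker functions, where

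$$
C(\nu'_v)=\nu'_v(\delta)\prod_{(i,k)\in N_1}\gamma(1,\nu'_{i,v}/\nu'_{k,v})^{-1}.\tag{3.5}
$$

Here $\delta$ is a diagonal matrix with entries $\pm1$, independent of $v$.

Each rank-one factor of $C\mathcal I$ is an entire operator times $L(1,\nu'_{i,v}/\nu'_{k,v})$ with $i<k$. By (3.4), these factors are finite. Composing with the Whittaker quotient maps on the blocks, we obtain maps

$$
\iota_v:I(\nu'_v)\longrightarrow\Sigma_v
$$

that preserve Whittaker functions.

**At $p$.** Let $f'\in I(\nu'_p)$ be the function supported on $\bar BN(\mathbb Z_p)$ and equal to 1 on $N(\mathbb Z_p)$. Define $f\in I(\nu_p)$ in the same way. Let $\alpha'$ be the unnormalized inducing character of $I(\nu'_p)$.

Let $I_r\supset J_r$ be the subgroups of $H(\mathbb Z_p)$ that are upper triangular, respectively upper unipotent, modulo $p^r$. For large $r$, the group $I_r$ acts on $f'$ through $\alpha'$. For a dominant diagonal matrix $t$ with $p$-power entries, we have $U_tf'=\alpha'(t)f'$.

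By (3.4), the normalized eigenvalue $(\alpha'\lambda)(t)$ is a unit. It is independent of $\xi$, because $\alpha'_l=\xi_p$ and $\xi_p(p)p^j=1$.

**At $S$.** The representation $\Sigma_\ell$ depends on $\xi$ only through

$$
X_\ell=\xi_\ell(\ell)=\hat\xi(\ell)^{-1}.
$$

The representation induced from $\tau_{1,\ell},\dots,\tau_{l-1,\ell}$ is irreducible, since these are unitary up to a common twist. So $\Sigma_\ell$ is irreducible for all but finitely many $X_\ell\in\mathbb C^\times$.

The restriction of $\Sigma_\ell$ to $H(\mathbb Z_\ell)$ is independent of $X_\ell$. Hence so is its line of newvectors. Fix a generator $\varphi_S$ of the product of these lines, with values in the $\overline{\mathbb Q}$-valued Whittaker functions of $\tau_S$. Let $K_1^p$ be the corresponding tame level.

**At $\infty$.** Choose $\nu_\infty$, with exponents $a_i$, so that $\Pi_\infty$ is a constituent of $I(\nu_\infty)$ and

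$$
\nu_{i,\infty}/\nu_{n+1-i,\infty}=y^{a_i-a_{n+1-i}}\operatorname{sgn}(y)\qquad(i\le m).
$$

Put $\nu^0=\nu_\infty\mu^{-1}$ and $\nu'^0=\nu'_\infty\lambda^{-1}$. Neither depends on $\xi$.

A principal series $I(\nu)$ with decreasing exponents has its generic constituent as a quotient [J, Lemma 2.5]. The generic quotients $\pi_0,\pi'_0$ of $I(\nu^0),I(\nu'^0)$ are tempered and have cohomology with trivial coefficients.

We take relative Lie algebra cohomology of $\mathrm{GL}_k(\mathbb R)$ with respect to $\mathrm{SO}(k)\mathbb R_{>0}$. Sun's non-vanishing theorem [Su] provides cocycles $\omega_0,\omega'_0$ for $\pi_0,\pi_0'$, of degrees $\lfloor n^2/4\rfloor$ and $\beta$, such that

$$
Z\big(\tfrac12,(\omega_0\wedge\omega'_0)(\mathfrak x)\big)\ne0 .\tag{3.6}
$$

Here $\mathfrak x$ generates $\bigwedge^{\rm top}(\mathfrak{gl}_{n-1}/\mathfrak{so}_{n-1})$. We may take $\omega_0$ to be an eigenvector for the component group.

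Multiplication of functions gives maps

$$
I(\nu^0)\otimes F_\mu\to\Pi_\infty,\qquad I(\nu'^0)\otimes F_\lambda\to I(\nu'_\infty)\xrightarrow{\ \iota_\infty\ }\Sigma_\infty .
$$

They factor through $\pi_0\otimes F_\mu$ and $\pi'_0\otimes F_\lambda$. Indeed, non-generic constituents have non-maximal Gelfand–Kirillov dimension, and tensoring with a finite-dimensional representation preserves this dimension. On the other hand, every nonzero subrepresentation of either target is generic. For $\Sigma_\infty$, this follows from [J, Lemma 2.5], because (3.1) puts its blocks in Langlands order.

Thus $\omega_0,\omega'_0$ give cocycles $\omega,\omega'$ with values in $\Pi_\infty\otimes F_\mu^\vee$ and $\Sigma_\infty\otimes F_\lambda^\vee$.

### 3.3 The global class

By (3.1), $\tau$ lies in the closed positive chamber. No two of its blocks differ by a power of $|\det|$. The Eisenstein series is therefore holomorphic at $\tau$ [MW].

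Put

$$
Y(K)=H(\mathbb Q)\backslash H(\mathbb A)/\mathrm{SO}(n-1)\mathbb R_{>0}K .
$$

Apply the Eisenstein series to $\omega'\otimes\iota_p(f')\otimes\varphi_S$, with normalized spherical sections elsewhere. This defines

$$
e_\xi\in\mathrm H^\beta\big(Y(K_1^pJ_r),F_\lambda^\vee\big).
$$

The Whittaker coefficient of the Eisenstein series is the product of the local Jacquet integrals [Sh]. Compared with spherical Whittaker functions normalized to be 1 at the identity, the unramified places contribute a factor $\doteq B(\xi)^{-1}$, where

$$
B(\xi)=\prod_{k<l}L^{S\cup\{p,\infty\}}(1,\tau_k\otimes\tau_l^{-1})\in\mathbb C^\times.\tag{3.7}
$$

Let $V\subset\mathrm H_{\dim N_1}(\mathfrak u,F_\lambda)$ be the Kostant constituent with highest weight vector $\bigwedge^{\rm top}\mathfrak n_1\otimes v_\lambda$.

**Lemma 4.** *Consider the classes in $\mathrm H^\beta(Y(K_1^pJ_r),F_\lambda^\vee)$ that have the spherical Hecke eigenvalues of $\Sigma$, and on which $I_r$ and the $U_t$ act through $\alpha'$. They form a space of dimension at most one.*

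*If $e_\xi\ne0$, then restricting $\omega'$ to $\mathfrak p'$ and evaluating sections at 1 gives a nonzero class*

$$
\bar\omega\in\mathrm H^{m-1}\big(\mathfrak m',\mathrm{SO}(2)^{m-1};\tau'_\infty\otimes V^\vee\big).
$$

*Proof.* By [Fr, FS] and strong multiplicity one [JS], the generalized spherical eigenspace is computed by the automorphic forms with cuspidal support $\tau$.

Franke's filtration of this space [Fr, Theorem 14] is indexed by discrete representations of Levi subgroups having this support, with parameter in the closed positive chamber. No two blocks are twists by powers of $|\det|$. By [MW] there is consequently only one such datum up to isomorphism, and it has no nontrivial automorphisms. The space is therefore

$$
\operatorname{Ind}_P^H\big(\tau\otimes\mathbb C[\mathfrak a]\big),
$$

where $\mathfrak a$ is the Lie algebra of the centre of $M$ modulo the centre of $H$.

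Compute its cohomology using Shapiro's lemma and Kostant's theorem [BW, III.3]. Only $V^\vee$ has the required infinitesimal character. The $\mathfrak a$-cohomology of $\mathbb C[\mathfrak a]$ is $\mathbb C$, in degree zero. Each $\mathrm{GL}_2$ block contributes, in degree one, the regular representation of $\mathrm O(2)/\mathrm{SO}(2)$.

Since $M$ has a block of size one, $\mathrm{SO}(n-1)\cap M$ surjects onto $(\mathrm O(2)/\mathrm{SO}(2))^{m-1}$. Its invariants thus have dimension at most one, and by (3.3) they lie in degree $\beta$. This computation also proves the assertion about $\bar\omega$.

So the cohomology contains at most one copy of $\Sigma_f$. Its tame newvectors form a line. The eigenspace at $p$ injects into the corresponding eigenspace of the Jacquet module. That eigenspace has dimension at most one, since the $\nu'_{k,p}$ are distinct by (3.4). ∎

## 4. A module of rank one

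Let $\mathcal O$ be the ring of integers of a sufficiently large finite extension of $\mathbb Q_p$. Put

$$
\Lambda=\mathcal O[[\mathbb Z_p^\times]][1/p],\qquad\Lambda_r=(\mathcal O/p^r)[(\mathbb Z/p^r)^\times].
$$

An *Iwasawa function* is an element of $\Lambda\otimes_{\mathcal O}\mathbb C$. Equivalently, it is the transform of a bounded measure with values in a finite extension of $\mathbb Q_p$. It is a function on the characters of $\mathbb Z_p^\times$, which form finitely many open discs. We consider only the discs of our chosen sign. Each contains infinitely many $\hat\xi$ with $\xi\in\Xi$.

By Weierstrass preparation, an Iwasawa function that is nonzero on a disc has finitely many zeros there. Moreover, a quotient of Iwasawa functions with no poles is an Iwasawa function.

Fix a neat open normal subgroup $K^p\subset K_1^p$, unchanged outside $S$. For large $r$, let $g\in I_r$ act on $\Lambda_r$ by

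$$
[g_{ll}]\prod_{k\ne l}\nu'_{k,p}(g_{kk})\,g_{kk}^{\lambda_k}.\tag{4.1}
$$

Then $c\mapsto\hat\xi(c)v_\lambda$ is an equivariant map from $\Lambda_r$ to the reduction modulo $p^r$ of a lattice in $F_\lambda\otimes\alpha'$. Hence $e_\xi$ defines a $\hat\xi$-linear functional $\langle e_\xi,\cdot\rangle$ on

$$
\mathcal H=\Big(\varprojlim_r\mathrm H_\beta\big(Y(K^pI_r),\Lambda_r\big)^{\rm ord}\Big)[1/p].
$$

To define it, scale $e_\xi$ to be integral, pair, and scale back. The scalar may depend on $\xi$ arbitrarily. We call the elements of $\mathcal H\otimes_{\mathcal O}\mathbb C$ *$\Lambda$-adic cycles*.

We use Hida's control and weight-independence theorems [Hi; KT, §6]. They say that the ordinary homology of the tower is computed by a perfect complex over the Iwasawa algebra of the diagonal torus, whose specializations compute ordinary homology with algebraic coefficients and nebentypus.

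Base change this complex along (4.1). It follows that $\mathcal H$ is finitely generated over $\Lambda$. It also follows that the specialization

$$
\mathcal H\otimes_{\Lambda,\hat\xi}\mathbb C\longrightarrow\mathrm H_\beta\big(Y(K^pI_r),F_\lambda\otimes\alpha'\big)^{\rm ord}\tag{4.2}
$$

is an isomorphism for all but finitely many $\xi\in\Xi$. The exceptions lie in the support of the $\Lambda$-torsion in degree $\beta-1$.

We will construct cycles by compactness. Suppose that $z_r\in\mathrm H_\beta(Y(K^pI_r),\Lambda_r)$ and that $\langle e_\xi,z_r\rangle$ converges to $c(\xi)$ for each $\xi$. The homology groups are finite, so a subsequence of $(z_r)$ converges in their inverse limit. Its ordinary projection is a $\Lambda$-adic cycle $\mathcal Z$ with $\langle e_\xi,\mathcal Z\rangle=c(\xi)$ for all $\xi$. We may enlarge $\mathcal O$, work at a deeper tame level and push forward, or apply a fixed finite linear combination of translations by $H(\mathbb Q_S)$.

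**Lemma 5.** *Let $\mathcal Z_0$ be a $\Lambda$-adic cycle with $\langle e_\xi,\mathcal Z_0\rangle\ne0$ for all $\xi\in\Xi$. There is an Iwasawa function $D$, nonzero on each disc, with the following property. For every $\Lambda$-adic cycle $\mathcal Z$ there is an Iwasawa function $F$ such that*

$$
D(\hat\xi)\langle e_\xi,\mathcal Z\rangle=F(\hat\xi)\langle e_\xi,\mathcal Z_0\rangle\qquad\text{for all }\xi\in\Xi.
$$

*Proof.* Enlarge $\mathcal O$ so that $\mathcal Z_0\in\mathcal H$. The spherical eigenvalues of $e_\xi$ at $\ell$ are Laurent polynomials in $\hat\xi(\ell)^{-1}$, with coefficients in a fixed number field. The normalized $U_t$-eigenvalues are constant. Thus all these eigenvalues are specializations of elements of $\Lambda$.

Let $\mathcal M$ be the largest quotient of $\mathcal H$ on which the Hecke operators act by these elements and $K_1^p/K^p$ acts trivially. Every functional $\langle e_\xi,\cdot\rangle$ factors through $\mathcal M$.

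By (4.2) and Lemma 4, $\mathcal M$ has rank at most one on each disc. The image of $\mathcal Z_0$ is not torsion on any disc. Hence $\mathcal M/\Lambda\mathcal Z_0$ is a finitely generated torsion module there. Take $D$ to annihilate it. ∎

The essential point is that $D$ does not depend on $\mathcal Z$.

## 5. Rankin–Selberg cycles

Let $\mathcal X$ be the infinite set of finite-order Hecke characters $x$ of $p$-power conductor such that:

- $\hat x$ is trivial on the torsion subgroup of $\mathbb Z_p^\times$;
- all characters $\nu_{i,p}\nu'_{k,p}x_p$ with $k\ne l$ are ramified.

Multiplication by $x$ preserves $\Xi$ and each disc. Put

$$
A(x)=\prod_{k<l}L^{(p)}(\tfrac12,\Pi\times\tau_k\otimes x)\prod_{k\ne l,\ i+k\le n}\gamma(\tfrac12,\nu_{i,p}\nu'_{k,p}x_p)^{-1}.
$$

Each L-value here has the form $L^{(p)}(1,\Pi^u\times\sigma)$, with $\sigma$ unitary cuspidal of rank less than $n$. By non-vanishing on $\operatorname{Re}s=1$ [Sh], we have $A(x)\in\mathbb C^\times$. Hypothesis (R) is used only to arrange that these auxiliary values are non-central.

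Let $W$ belong to the Whittaker model of $\Pi_S$. Form its Rankin–Selberg integral against the $x$-twist of the Whittaker function of $\varphi_S$. Divide by

$$
\prod_{\ell\in S}\prod_{k\le l}L(s,\Pi_\ell\times\tau_{k,\ell}\otimes x_\ell)
$$

and evaluate at $s=\frac12$. The result $Q_{x,W}$ is a Laurent polynomial in the $X_\ell$ [JPSS, CPS]. We regard it as an Iwasawa function.

When $\Sigma_S$ is irreducible, the normalized zeta integral is a nonzero invariant pairing, and $\varphi_S$ generates $\Sigma_S$. Also, $\hat x(\ell)$ takes each value only finitely often as $x$ varies. We obtain:

> **(5.1)** For each point $y$ of a disc and all but finitely many $x\in\mathcal X$, there is a $\overline{\mathbb Q}$-valued $W$ with $Q_{x,W}(y\hat x^{-1})\ne0$.

**Proposition 6.** *For every $x\in\mathcal X$ and every $W$, there is a $\Lambda$-adic cycle $\mathcal Z_{x,W}$ such that*

$$
\langle e_\xi,\mathcal Z_{x,W}\rangle=c\,A(x)\,Q_{x,W}(\hat\xi)\,\frac{\mathcal L(x\xi)}{B(\xi)}\qquad(\xi\in\Xi),\tag{5.2}
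$$

*where $c\ne0$ is independent of $x$, $W$ and $\xi$.*

*Proof.* **Step 1: invariant vectors.** By (3.2) and the branching law, $F_\mu\otimes F_\lambda$ has a unique $H$-invariant line. Since $\bar{\mathbf B}zH$ is dense, this line has a generator $\phi_j$ with $\phi_j(z)=1$.

Apply the same observation to the weight $(1^m,0^{n-m})$ of $\mathrm{GL}_n$ and each of the two weights

$$
(0^l,(-1)^{m-1}),\qquad(0^{l-1},(-1)^m)
$$

of $H$. The ratio of the two invariant vectors is a right $H$-invariant rational function $\varrho$ on $\mathbf G$. It satisfies

$$
\varrho(z)=1,\qquad\varrho\big((q,\bar b')g\big)=\bar b'_{ll}\,\varrho(g)\tag{5.3}
$$

for $q$ in the lower parabolic of type $(m,n-m)$ and $\bar b'\in\bar B$. Comparing on the open orbit gives $\phi_{j+1}=\varrho\phi_j$.

**Step 2: level groups.** Choose $r_0\ge2$ so that $x_p$, the $\nu_{i,p}$, and the $\nu'_{k,p}$ with $k\ne l$ are trivial on $1+p^{r_0}\mathbb Z_p$. Put

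$$
t=\big(\operatorname{diag}(p1_m,1_{n-m}),\ \operatorname{diag}(p^{n-2},\dots,p,1)\big),\qquad t_u=t_0t^u,\qquad g_u=z^{-1}t_u,
$$

where $t_0$ is a dominant diagonal element with $p$-power entries. Define

$$
H_u=\{g\in H(\mathbb Q_p):zgz^{-1}\in\bar{\mathbf B}\,t_u\mathbf N(\mathbb Z_p)t_u^{-1}\}.
$$

The orbit map is a homeomorphism onto the open orbit. We can therefore choose $t_0$ so that every element of $H_0$ is congruent to 1 modulo $p^{r_0}$.

For $g\in H_u$, write $zgz^{-1}=\bar bv$ with $v\in t_u\mathbf N(\mathbb Z_p)t_u^{-1}$. Then $\bar b\equiv1\pmod{p^{r_0}}$, and

$$
g_u^{-1}gg_u=(t_u^{-1}\bar bt_u)(t_u^{-1}vt_u).
$$

It follows that $H_u=H(\mathbb Q_p)\cap g_u\mathbf Jg_u^{-1}$, where $\mathbf J$ is the subgroup of $\mathbf G(\mathbb Z_p)$ that is upper unipotent modulo $p^{r_0}$. In particular, $H_u$ is a compact open subgroup.

For $u\ge r$, the second component of $g_u^{-1}gg_u$ lies in $I_r$. Modulo $p^r$, its diagonal is that of the second component $\bar b'$ of $\bar b$.

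As $u\to\infty$, the groups $t_u\mathbf N(\mathbb Z_p)t_u^{-1}$ shrink to a compact subgroup of $(\mathrm{GL}_m\times\mathrm{GL}_{n-m})\times\{1\}$. By (5.3), $\varrho(vz)\to1$ uniformly. Since $1=\varrho(zg)=\bar b'_{ll}\varrho(vz)$, we obtain

$$
\bar b'_{ll}\longrightarrow1\quad\text{uniformly on }H_u .\tag{5.4}
$$

**Step 3: the period.** The vectors $\omega$, $f$ and $W$ define a cuspidal class $e_\Pi(W)$ with coefficients in $F_\mu^\vee$. By [Bo], we may regard it as compactly supported.

Choose a sufficiently small tame level $L^p$ and put

$$
\widetilde Y_u=H(\mathbb Q)\backslash H(\mathbb A)/\mathrm{SO}(n-1)L^pH_u .
$$

This space has dimension $\lfloor n^2/4\rfloor+\beta$. Its map to the locally symmetric space of $\mathrm{GL}_n$ is proper. Define

$$
\mathcal P_u=\operatorname{vol}(L^p)\int_{\widetilde Y_u}\big\langle g_u\cdot(e_\Pi(W)\times e_\xi),\phi_j\big\rangle\,x(\det).
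$$

Cusp forms are rapidly decreasing, so this is a constant times $\operatorname{vol}(H_u)^{-1}$ times a finite sum of global Rankin–Selberg integrals at $s=\frac12$. These unfold as usual [Ma, LLS]. We compute the factors at $p$ and $\infty$.

Let $\alpha$ be the unnormalized inducing character of $f\otimes f'$. Apply (2.1) to the $x_p$-twist of $g_u(f\otimes f')$. The integrand is supported on $H_u$. By (5.4), it is constantly $\alpha(t_u)$ there once $u$ is large in terms of $\xi$. Analytic continuation gives

$$
Z_p(s)=\frac{\alpha(t_u)\operatorname{vol}(H_u)}{G(s;\nu_p,\nu'_px_p)}.
$$

At $\infty$, multiplication by $\phi_j$ does not change the left side of (2.1), because $\phi_j(zg)=1$. After twisting the exponents, both $(\nu^0,\nu'^0)$ and $(\nu^0\mu,\nu'^0\lambda)$ lie in the range of convergence. Analytic continuation therefore gives

$$
Z(s,F\phi_j)=\frac{G(s;\nu^0,\nu'^0)}{G(s;\nu_\infty,\nu'_\infty)}Z(s,F).
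$$

By (2.2), the ratio of the gamma factors at $s=\frac12$ is

$$
\prod_{i+k\le n}(2\pi\mathrm i)^{-\mu_i-\lambda_k}\,\frac{\Gamma(\frac12+a_i+b_k)}{\Gamma(n+1-i-k)} .
$$

It is finite and nonzero by (3.2). The remaining archimedean integral is the nonzero constant (3.6).

The signs in $G$ at $p$ and $\infty$ have constant product, since $\xi_p(-1)\xi_\infty(-1)=1$ and $x_p(-1)=1$. The terms with $k=l$ have $i\le m$, and they give exactly the factors in (1.1) for $x\xi$. The other terms at $p$ are those in $A(x)$.

Including (3.7) and the factors at $S$, we find that $\alpha(t_u)^{-1}\mathcal P_u$ equals the right side of (5.2) for all large $u$. The global integral is entire in $s$, so this calculation and (5.1) also prove that $\mathcal L$ is finite on $\Xi$.

**Step 4: interpolation.** Put $\kappa=(\mu,\lambda)$. Pass to p-adic local systems by replacing a section $\sigma(g)$ with $g_p^{-1}\sigma(g)$. Then $\kappa(t_u)\mathcal P_u$ is computed using the coefficient vector

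$$
\phi_{j,u}=\kappa(t_u)g_u^{-1}\phi_j,\qquad\phi_{j,u}(v)=\phi_j(t_uvt_u^{-1}z)\quad(v\in\mathbf N).
$$

As $u\to\infty$, the element $t_uvt_u^{-1}$ converges to an element of $(\mathrm{GL}_m\times\mathrm{GL}_{n-m})\times\{1\}$ that depends only on the first component of $v$. Thus

$$
\phi_{j,u}\longrightarrow\phi^\Pi\otimes v_\lambda
$$

for some $\phi^\Pi\in F_\mu$. By (5.3) and $\phi_{j+1}=\varrho\phi_j$, the vector $\phi^\Pi$ is independent of $j$.

Scale $e_\Pi(W)$ and all the $\phi_{j,u}$ by fixed constants to make them integral. Given $r$, choose $u\ge r$ so that (5.4) and this last convergence hold modulo $p^r$. This is possible because only finitely many $j$ occur.

The vector $\phi_{j,u}$ is invariant under $g_u^{-1}H_ug_u$. On this group, the character (4.1) agrees with $\lambda$ modulo $p^r$. Hence $\phi^\Pi\otimes1$ is an invariant vector in $(F_\mu/p^r)\otimes\Lambda_r$.

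Take the fundamental class of $\widetilde Y_u$ with coefficient $x(\det)\,\phi^\Pi\otimes1$. Cap it with the pullback of $e_\Pi(W)$, and push it forward to $Y(K^pI_r)$. This gives a compact homology class of degree $\beta$ with coefficients in $\Lambda_r$.

By (P$_m$) and (3.4), $(\alpha\kappa)(t)$ is a unit. Both it and $(\alpha\kappa)(t_0)$ are independent of $\xi$. Multiply our homology class by $(\alpha\kappa)(t)^{-u}$ to obtain $z_r$.

By Step 3, $\langle e_\xi,z_r\rangle$ converges to a fixed nonzero multiple of the right side of (5.2), for every $\xi$. The compactness argument of §4 now gives $\mathcal Z_{x,W}$. ∎

## 6. The boundary cycle

**Proposition 7.** *Suppose that some $e_\xi$ is nonzero. Then there is a $\Lambda$-adic cycle $\mathcal Z_0$ such that*

$$
\langle e_\xi,\mathcal Z_0\rangle\doteq\prod_{k<l}\mathcal E(1,\nu'_k/\nu'_l).\tag{6.1}
$$

*For each $\xi$, this pairing is the value at $e_\xi$ of a functional on Betti cohomology defined over $\overline{\mathbb Q}$.*

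The right side of (6.1) is finite and nonzero by (3.4).

*Proof.* **Step 1: a closed cycle.** Take a tame level $K'^p$ that is a sufficiently deep principal congruence subgroup at $S$ and maximal elsewhere. Put

$$
Y'_r=P'(\mathbb Q)\backslash P'(\mathbb A)/\mathrm{SO}(2)^{m-1}\big(K'^pJ_r\cap P'(\mathbb A_f)\big).
$$

This is a bundle with compact nilmanifold fibres over a product of $m-1$ modular curves. It maps to $Y(K'^pI_r)$, and the local system $\Lambda_r$ is constant on it.

Let $\mathcal C$ be the image of

$$
\big(N_1(\mathbb Q)\backslash N_1(\mathbb A)\big)\times\{\operatorname{diag}(y^{1/2},y^{-1/2}):y>0\}^{m-1}.
$$

It is a Borel–Moore cycle of dimension $\beta$, lying over the product of the geodesics from $0$ to $\infty$. It maps isomorphically between levels $r$, because $N_1(\mathbb Z_p)\subset J_r$. If $m=1$ it is already compact. In general we close it by a Manin–Drinfeld type argument.

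Choose distinct primes $q_+,q_-\in S$. In the $k$-th copy of $\mathrm{SL}_2$, let $\Phi_k^+$ be the upper unipotent group over $\mathbb Z_{q_+}$. Let $\Phi_k^-$ be the lower unipotent group over $\mathbb Z_{q_-}$.

These groups commute. Their product $\Phi$ acts on $Y'_r$ through a finite group of order prime to $p$. With $\operatorname{av}$ denoting averaging, define the $p$-integral idempotent

$$
\epsilon=\prod_{k<m}(1-\operatorname{av}\Phi_k^+)(1-\operatorname{av}\Phi_k^-).
$$

In the $k$-th modular curve, take small disjoint invariant neighbourhoods of the $\Phi$-orbits of the cusps $\infty$ and $0$. Let $\mathcal U_k^+$ and $\mathcal U_k^-$ be their preimages in $Y'_r$, and let $\mathcal U$ be the union of all these sets. Then $\mathcal C$ defines a class in $\mathrm H_\beta(Y'_r,\mathcal U)$.

The group $\Phi_k^\pm$ fixes every cusp defining $\mathcal U_k^\pm$. Consider an intersection of our sets that involves $\mathcal U_k^\pm$. It fibres over the product of this finite set of cusps and an open subset of the other modular curves. Its fibres are homotopy equivalent to compact nilmanifolds.

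On those fibres, $\Phi_k^\pm$ acts by deck transformations of coverings of nilmanifolds of degree prime to $p$. Such coverings induce isomorphisms on homology with $\mathcal O/p^r$ coefficients. By the Leray spectral sequence, $\Phi_k^\pm$ acts trivially on the homology of the intersection.

Mayer–Vietoris now gives $\epsilon\,\mathrm H_*(\mathcal U,\mathcal O/p^r)=0$. Therefore $\epsilon\mathcal C$ lifts to a compact cycle

$$
\mathcal C_r\in\mathrm H_\beta(Y'_r,\mathcal O/p^r).
$$

The same argument, using Nomizu's theorem on the fibres, lifts $\epsilon(\mathcal C\otimes v_\lambda)$ to a compact cycle with coefficients in $F_\lambda(\overline{\mathbb Q})$.

**Step 2: evaluation.** Choose $g\in H(\mathbb Z_S)$ with $\varphi_S(g)\ne0$. Let $\mathsf e$ be the projector for $Z_M(\mathbb Z_S)$ onto the central character of $\tau$, where $Z_M$ is the centre of $M$. Put

$$
\mathsf t=\mathsf t_1\mathsf e\,g,\qquad\mathsf t_1\in\overline{\mathbb Q}[M_2(\mathbb Q_S)].
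$$

We take $K'^p$ deep enough in terms of $\mathsf t$. The vector $w_S=(\mathsf t\varphi_S)(1)\in\tau'_S$ is independent of $\xi$. By irreducibility, the possible vectors $w_S$ span $\tau'_S$.

The restriction of $\mathsf te_\xi$ to $Y'_r$ is represented by its constant term along $U$ [Sc]. This is the sum of the inducing section and terms in which the blocks are permuted. The central characters of the blocks are distinct on $\mathbb Z_S^\times$, so $\mathsf e$ kills all the permuted terms on $P(\mathbb A)$.

The remaining term is cuspidal on $M'$, and so defines a compactly supported class on $Y'_r$. Consequently $\langle\mathsf te_\xi,\mathcal C_r\rangle$ converges to the integral of this term over $\epsilon(\mathcal C\otimes v_\lambda)$. By §4, these integrals are the values of a $\Lambda$-adic cycle $\mathcal Z_0$. The last sentence of Step 1 gives the rationality assertion.

The integral is a fixed linear functional of the value at 1 of the inducing section, regarded as a vector of $\tau'$. Only its components at $p$ and $\infty$ depend on $\xi$.

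At $p$, the restriction of $\mathcal If'$ to $N\cap M$ is the characteristic function of $(N\cap M)(\mathbb Z_p)$. Thus $\iota_p(f')(1)$ is $C(\nu'_p)$ times the fixed product of the ordinary vectors in $\tau'_p$.

At $\infty$, evaluate $\omega'_0$ on the tangent space to $\mathcal C$ and lift the result to $f_0\in I(\nu'^0)$. The required vector is $\iota_\infty(f_0v_\lambda)(1)$. Since $v_\lambda=1$ on $N$, we have

$$
\mathcal I(f_0v_\lambda)|_M=(\mathcal If_0)|_M\cdot v_\lambda|_M .
$$

This holds first in the range of convergence and then by continuation. The normalized operator $C(\nu'^0)\mathcal I$ is holomorphic at $\nu'^0$, and $v_\lambda|_{M_2}$ is independent of $j$. The required vector is therefore $C(\nu'_\infty)/C(\nu'^0)$ times a fixed vector, where the ratio is evaluated using (2.2).

We conclude that

$$
\langle e_\xi,\mathcal Z_0\rangle=\text{constant}\cdot C(\nu'_p)\frac{C(\nu'_\infty)}{C(\nu'^0)}.
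$$

The $\xi$-dependent signs in (3.5) cancel between $p$ and $\infty$. Only the roots $(k,l)$ with $k<l$ contribute factors depending on $\xi$. Formula (2.2) gives (6.1), provided the constant is nonzero.

**Step 3: non-vanishing.** Take $\xi$ with $e_\xi\ne0$. By Lemma 4, $\bar\omega\ne0$. Integration over the $N_1$-nilmanifold with coefficient $v_\lambda$ is pairing with the highest weight vector of $V$.

Our integral is thus the modular symbol of the Eichler–Shimura class determined by $\bar\omega$, $\epsilon w_S$ and the ordinary vectors. It is evaluated on $\{0,\infty\}^{m-1}$ and the highest weight vector. For $m=1$, it is nonzero simply because $\bar\omega\ne0$.

For $m>1$, average $w_S$ over $\operatorname{diag}(\mathbb Z_S^\times,1)$ in each block, against Dirichlet characters $\eta_k$ unramified outside $S\cup\{p\}$. This averaging commutes with $\epsilon$. Choose $\eta_k$ highly ramified at every prime of $S$, and such that $\nu'_{k,p}\eta_{k,p}$ is unramified. Its parity can be prescribed freely.

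The modular symbol becomes a Hecke zeta integral for $\bigotimes_{k<m}\tau_k\otimes\eta_k$, at the leftmost critical points $s=1-b_k$. We check its factors.

- *At $\infty$.* The two parities give a basis of the dual of each two-dimensional Eichler–Shimura space. Some choice of parities therefore detects $\bar\omega$.
- *At $p$.* The zeta integral of the ordinary vector is a nonzero multiple of $L(s,\nu'_{k,p}\eta_{k,p})$. Its ratio to the full Euler factor is a nonzero multiple of $L(s,\nu'_{n-k,p}\eta_{k,p})^{-1}$. This is nonzero by (3.4), since $b_k-b_{n-k}\ge2$.
- *At $S$.* The local L-factors and their duals equal 1, and the zeta functionals are nonzero. At $q_+$, a suitable Kirillov function supported on $q_+^{-1}\mathbb Z_{q_+}^\times$ has nonzero zeta integral and zero average under $\Phi_k^+$. At $q_-$, use a Weyl translate of such a vector and the local functional equation.
- *The global L-values.* The values $L(1-b_k,\tau_k\otimes\eta_k)$ are non-central critical values, since the weights are at least 3. They are nonzero by the functional equation and non-vanishing on $\operatorname{Re}s\ge1$.

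Hence some choice of $w_S$, and so some choice of $\mathsf t_1$, gives a nonzero constant. ∎

## 7. Proof of the main results

### 7.1 Interpolation on $\Xi$

We first carry out all of §§7.1–7.3 for $n=2$. In that case $l=1$ and there are no auxiliary forms. We may then use Theorem 1 for $\mathrm{GL}_2$ when treating $n>2$.

If every $e_\xi$ vanishes, then (5.1) and (5.2) give $\mathcal L=0$ on $\Xi$, and there is nothing to prove on $\Xi$. Otherwise, take $\mathcal Z_0$ from Proposition 7 and put

$$
\mathcal D(\xi)=B(\xi)\prod_{k<l}\mathcal E(1,\nu'_k/\nu'_l).
$$

We claim that $\mathcal D$ is the restriction of an Iwasawa function, and that its values on $\Xi$ lie in one $\overline{\mathbb Q}$-line. The inverse Euler factors at $S$ are algebraic polynomials in the $\hat\xi(\ell)$, so it suffices to treat the factors with $L^{(p)}$ in place of the partial L-function.

For $k<m$, the factor is

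$$
\mathcal L_1\big(\tau_k\otimes|\det|^{1-s_m},\xi^{-1}\big),
$$

to which the case $n=2$ applies.

For odd $n$ there is one more factor. Put $\omega=\tau_m\tau_l^{-1}$. Our parity choice gives $\omega_\infty|\cdot|=y^e$, with $e=b_m-b_l+1$. Hence $\gamma(1,\omega_\infty)^{-1}=2\Gamma(e)(2\pi\mathrm i)^{-e}$. The functional equation yields

$$
\mathcal E(1,\omega)L^{(p)}(1,\omega)=\tfrac12\prod_{\ell\in S}\varepsilon(1,\omega_\ell,\psi_\ell)\cdot L^{(p)}(0,\omega^{-1}).
$$

The epsilon factors are monomials in the $\hat\xi(\ell)$. The last factor is interpolated by a Kubota–Leopoldt function, which has no pole because $\omega$ has nontrivial conductor away from $p$. This proves the claim.

Now apply Lemma 5 to $\mathcal Z_{x,W}$. Using (5.2), (6.1) and $A(x)\ne0$, we obtain Iwasawa functions $F_{x,W}$ such that

$$
D(\hat\xi)\,Q_{x,W}(\hat\xi)\,\mathcal L(x\xi)=F_{x,W}(\hat\xi)\qquad\text{for all }\xi\in\Xi.\tag{7.1}
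$$

Fix a disc. Whenever $Q_{x,W}$ is not identically zero on it, put

$$
R(y)=\frac{F_{x,W}(y\hat x^{-1})}{D(y\hat x^{-1})\,Q_{x,W}(y\hat x^{-1})}.\tag{7.2}
$$

By (7.1), $R(\hat\xi)=\mathcal L(\xi)$ for all but finitely many $\xi\in\Xi$ in the disc. The meromorphic function $R$ is therefore independent of $(x,W)$.

Let $y$ be any point of the disc. The function $D$ has finitely many zeros and does not depend on $x$. By (5.1), we can choose $(x,W)$ so that the denominator in (7.2) is nonzero at $y$. So $R$ is regular at $y$. If $y=\hat\xi$ with $\xi\in\Xi$, the same choice gives $R(y)=\mathcal L(\xi)$.

Thus $R$ is an Iwasawa function, and it interpolates $\mathcal L$ at every point of $\Xi$.

### 7.2 Algebraicity

By Lemma 4, each $e_\xi$ spans a simultaneous eigenspace with algebraic eigenvalues. It is therefore a scalar multiple of a $\overline{\mathbb Q}$-rational class.

By [Cl] and multiplicity one in bottom degree, there is $\Omega_\Pi\in\mathbb C^\times$ such that $e_\Pi(W)/\Omega_\Pi$ is $\overline{\mathbb Q}$-rational for every $\overline{\mathbb Q}$-valued $W$.

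The expression $\alpha(t_u)^{-1}\mathcal P_u$ is a $\overline{\mathbb Q}$-rational pairing of these two classes. Together with Proposition 7, this gives

$$
\frac{\langle e_\xi,\mathcal Z_{x,W}\rangle}{\langle e_\xi,\mathcal Z_0\rangle}\in\Omega_\Pi\overline{\mathbb Q}.
$$

Also $Q_{x,W}(\hat\xi)$ is algebraic, because the local zeta integrals are rational functions of $\ell^{-s}$ with algebraic coefficients.

Given $\xi_1,\xi_2\in\Xi$, use (5.1) to choose one $x$ and algebraic vectors $W_1,W_2$ with $Q_{x,W_i}(\hat\xi_i\hat x^{-1})\ne0$. By (5.2), (6.1) and the algebraicity of $\mathcal D$, the values $\mathcal L(\xi_1)$ and $\mathcal L(\xi_2)$ lie in a common $\overline{\mathbb Q}$-line. Hence all values of $\mathcal L$ on $\Xi$ do.

### 7.3 The remaining critical values

If $\Pi$ satisfies (R) and (P$_h$), then $\Pi^\vee$ satisfies (R) and (P$_{n-h}$), with inducing characters $\nu_{n+1-i,p}^{-1}$. Let $N_\Pi$ be the prime-to-$p$ conductor of $\Pi$. We claim that, for $\xi\in\mathrm{Crit}_h$ of a fixed sign,

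$$
\mathcal L_h(\Pi,\xi)=c'\,\hat\xi(N_\Pi)^{-1}\,\mathcal L_{n-h}(\Pi^\vee,\xi^{-1})\tag{7.3}
$$

with a constant $c'\ne0$.

Apply the global functional equation, noting that $s_{n-h}=1-s_h$. The epsilon factors away from $p$ and $\infty$ give a constant times $\hat\xi(N_\Pi)^{-1}$.

At $p$, use $\gamma(s,\omega)\gamma(1-s,\omega^{-1})=\omega(-1)$ for the indices $i>h$. This produces the required gamma factors for $\Pi^\vee$, times a constant and $\xi_p(-1)^{n-h}$.

At $\infty$, the recursion (2.2) shows that

$$
\gamma(s_h,\Pi_\infty\otimes\xi_\infty)\prod_{i\le h}\frac{\Gamma(k_i)}{(2\pi\mathrm i)^{k_i}}
$$

is a constant multiple of

$$
(-1)^{j(n-h)}\prod_{i>h}\frac{\Gamma(1-k_i)}{(2\pi\mathrm i)^{1-k_i}}.
$$

The constant is nonzero because the point is critical. The two signs multiply to $\hat\xi(-1)^{n-h}$, which is constant. This proves (7.3).

For odd $n$, §§7.1–7.2 prove the theorem for $h=m$, and (7.3) gives it for $h=m+1$.

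For even $n$, put $s=\frac12+j+\mathsf w/2$. Sections 7.1–7.2 cover the critical points with $s\le1$, and (7.3) covers those with $s\ge0$. The critical points are symmetric about $\frac12$ and spaced by 1, so the two ranges overlap. The two Iwasawa functions then agree at infinitely many points of each disc, and hence coincide. If they are nonzero for a given sign, a nonzero value in the overlap identifies the two $\overline{\mathbb Q}$-lines.

For each sign, choose $\Omega^\pm$ spanning a $\overline{\mathbb Q}$-line that contains the values, and divide by it. For odd $n$, take the measure to be zero on the non-critical sign. This proves Theorem 1. ∎

### 7.4 The corollaries

*Proof of Corollary 2.* We argue as in [DJR, Ja]. The hypotheses give $\mu_m-\mu_{m+1}\ge2$, so both $\frac12$ and $\frac32$ are critical for $\Pi^u$. At $\frac32$, the expression (1.1) is nonzero for all sufficiently ramified $\chi$, by absolute convergence of the Euler product [JS].

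Thus $L_p$ is nonzero on every disc, and has only finitely many zeros. For sufficiently ramified $\chi$, the modifying factors at $\frac12$ are finite and nonzero. The corollary follows. ∎

*Proof of Corollary 3.* By [NT], $\mathrm{Sym}^rf$ is cuspidal automorphic. If $f$ has weight $k$, a twist of $\mathrm{Sym}^rf$ by a power of $|\det|$ is regular algebraic with $\mu_i-\mu_{i+1}=k-2>0$. It is unramified and ordinary at $p$. So (R) and (P$_h$) hold, and Theorem 1 applies. ∎
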